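\documentclass[a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\calA}{{\cal A}}
\newcommand{\calB}{{\cal B}}
\newcommand{\calJ}{{\cal J}}
\newcommand{\calT}{{\cal T}}
\newcommand{\MLAP}{\mbox{\rm\textsf{MLAP}}}
\newcommand{\MLAPD}{\mbox{\rm\textsf{MLAP-D}}}
\newcommand{\opt}{\mbox{\rm\textsf{opt}}}
\newcommand{\key}{\mbox{\rm\textsf{key}}}
\newcommand{\parent}{\textit{parent}}
\newcommand{\RandTree}{\mbox{\sc RandTreeD}}
\newcommand{\Exp}{\mathbb{E}}

\title{Multi-Level Aggregation with a Competitive Ratio\\ Logarithmic in the Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the \emph{Multi-Level Aggregation Problem} ({\MLAP}), requests appear over
time in a weighted rooted tree. An online algorithm serves them by buying
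subtrees that contain the root, and it pays both for these subtrees and for
the waiting of the requests. Bienkowski et al.\ gave an
$O(D^42^D)$-competitive algorithm for trees of depth $D$, and later work
reduced the ratio to $O(D)$. No bound sublinear in $D$ has been known, even
with randomization and even for the variant with deadlines.

We give a randomized $O(\log D)$-competitive algorithm for {\MLAP} with
arbitrary continuous waiting cost functions, as well as for the variant with
deadlines. On trees with $n$ nodes and any depth we obtain ratio
$O(\log\log n)$, where the previous bound was $O(\log n)$. The algorithm for
deadlines lets each node spend a random budget with a heavy-tailed
distribution. Waiting costs are handled by a deterministic online reduction to
deadlines that loses only a constant factor.
\end{abstract}

\section{Introduction}
\label{sec:intro}

When several requests can share the cost of a service, it pays to postpone
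some of them, but postponing has a price too. The Multi-Level Aggregation
Problem ({\MLAP}) models this tradeoff when the shared costs form a hierarchy,
as they do in multicast trees and supply chains. Requests are located in a
weighted rooted tree of depth $D$, and one service clears a subtree containing
the root, at a cost equal to its weight. Each request accumulates a waiting
cost until it is served. In the variant {\MLAPD}, it has a deadline instead.

\paragraph{One and two levels.}
For $D=1$ this is the TCP Acknowledgment Problem, which has a deterministic
$2$-competitive algorithm~\cite{dooly} and a randomized
$\mathrm{e}/(\mathrm{e}-1)$-competitive one~\cite{karlin}. For $D=2$ it is the
Joint Replenishment Problem. Here the optimal deterministic ratio lies between
$2.754$~\cite{jrp14} and $3$~\cite{jrp-online}, and it equals $2$ for
deadlines~\cite{jrp14}.

\paragraph{Many levels.}
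The first ratios depending only on $D$ are due to Bienkowski et
al.~\cite{mlap}: $O(D^42^D)$ for {\MLAP} and $D^22^D$ for {\MLAPD}. For
deadlines, Buchbinder, Feldman, Naor and Talmon~\cite{bfnt} obtained $O(D)$,
and the ratio $D$ appears in~\cite{mcmahan,ahmadian}. For waiting costs, Azar
and Touitou~\cite{at19} obtained $O(D^2)$, and Ahmadian, Chawla, Kumar, Purohit
and Zhang~\cite{ahmadian} recently reached $2D$. In terms of the number $n$ of
nodes, the best bound is $O(\log n)$~\cite{at20}. Turoczy and
Lin~\cite{turoczy} gave an $O(C)$-competitive algorithm for {\MLAPD}, where
$C=O(\min\{D,\log n\})$ is the caterpillar dimension of the tree.

All these algorithms for general trees are deterministic, and to our knowledge
randomization has not led to better bounds. The known lower bounds are
constants, and they already hold on paths: $4$ for deterministic
algorithms~\cite{mlap} and $\mathrm{e}$ for randomized ones~\cite{lu}.

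\subsection{Our Contributions}

Our main result is a randomized $O(\log D)$-competitive algorithm for {\MLAP}
and {\MLAPD}, against an oblivious adversary. Table~\ref{tab:results} compares
it with earlier work. The proof has two independent parts.

\begin{table}[ht]
\begin{center}
\begin{tabular}{r|l|l|l|}
 & \multicolumn{2}{c|}{previous (deterministic)} & new (randomized) \\
parameter & {\MLAP} & {\MLAPD} & both problems \\
\hline
depth $D$ & $2D$~\cite{ahmadian} & $D$~\cite{mcmahan,ahmadian} & $\mathbf{O(\log D)}$ \\
number of nodes $n$ & $O(\log n)$~\cite{at20} & $O(\log n)$~\cite{at20} & $\mathbf{O(\log\log n)}$ \\
caterpillar dimension $C$ & & $O(C)$~\cite{turoczy} & $\mathbf{O(\log (C+1))}$ \\
\hline
\end{tabular}
\end{center}
\caption{Upper bounds on the competitive ratio. Bold entries are proved here.}
\label{tab:results}
\end{table}

In Section~\ref{sec:reduction} we show that any $R$-competitive algorithm for
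{\MLAPD} yields a $(12R+2)$-competitive algorithm for {\MLAP} on the same tree.
The reduction is deterministic, so the optimal ratios of the two problems are
related in this way for deterministic algorithms too. The deadlines come from
growing a dual solution forward in time, in the spirit of the primal-dual
algorithms in~\cite{lrs,jrp-online}. The analysis uses covered subtrees and
their surplus, two notions from~\cite[Section~6]{mlap}.

In Section~\ref{sec:deadlines} we give the algorithm for {\MLAPD}, which runs
in polynomial time. As in~\cite{mlap,bfnt,at19}, a served node spends a budget
on its most urgent descendants, and as in~\cite{turoczy}, it keeps a timer that
records how far ahead it has looked. The new ingredients are the heavy-tailed
random budgets and a charging argument that exploits the nesting of the service
times along a path.

In Section~\ref{sec:general} we combine the two parts and replace $D$ by the
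caterpillar dimension, which gives the bound $O(\log\log n)$.

We do not settle the central question about {\MLAP}, namely whether some
algorithm has a ratio independent of the tree. It also remains open whether a
deterministic algorithm can achieve ratio $o(D)$. By our reduction, it is
enough to answer either question for deadlines.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Weighted trees.}
In an edge-weighted tree, the subtrees of the children of the root can be
treated separately, and the weight of each edge can be moved to its lower
endpoint~\cite{mlap}. We therefore work with a tree $\calT$ with root $q$ and
node weights $\ell_v>0$, in which each root-to-leaf path has at most $D$ nodes.
A node counts as its own ancestor and descendant, unless we say \emph{proper}.
For a set $Z$ of nodes, $\ell(Z)$ is its total weight and $Z_v$ is the set of
descendants of $v$ in $Z$. A \emph{service tree} is a subtree containing $q$.

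\paragraph{The problems.}
An instance $\calJ$ has finitely many requests. Request $\rho$ arrives at node
$\sigma_\rho$ at time $a_\rho$. A \emph{service} $(X,t)$, where $X$ is a
service tree, costs $\ell(X)$ and serves the requests pending in $X$ at time
$t$. Requests arriving at time $t$ are revealed before the service at time $t$.

In {\MLAP}, a request served at time $t$ also pays $\omega_\rho(t)$, where
$\omega_\rho$ is continuous, non-decreasing and zero up to time $a_\rho$. There
is a time horizon $H$, revealed at time $H$, by which all requests must be
served. (The discrete-time model reduces to this one~\cite[Section~9]{mlap}.)
In {\MLAPD}, request $\rho$ must be served within its \emph{window}
$[a_\rho,d_\rho]$, and waiting is free. The function $\omega_\rho$, or the
deadline $d_\rho$, is revealed when $\rho$ arrives.

\paragraph{Online algorithms.}
An online algorithm is \emph{$R$-competitive} if, for each fixed instance
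$\calJ$, its expected cost is at most $R\cdot\opt(\calJ)$, where $\opt(\calJ)$
is the optimum offline cost.

\paragraph{Checkpoints and the reference schedule.}
Fix an instance of {\MLAPD} and a node $v$. Let $\tau_0=-\infty$, and let
$\tau_{i+1}$ be the earliest deadline of a request in $\calT_v$ that arrives
strictly after $\tau_i$, as long as such a request exists. The times
$\tau_1<\dots<\tau_{N_v}$ are the \emph{checkpoints} of $v$. They split the
time axis into $N_v+1$ \emph{periods}
$(-\infty,\tau_1),[\tau_1,\tau_2),\dots,[\tau_{N_v},\infty)$. At time $t$, an
online algorithm knows all checkpoints up to and including $t$.

The next lemma is the argument behind the offline $2$-approximation
in~\cite[Section~8]{mlap}. We repeat it because we need the structure in
part~(c).

\begin{lemma}\label{lem:reference}
For each instance $\calJ$ of {\MLAPD} we have
$\sum_v\ell_vN_v\le\opt(\calJ)$. Moreover, there are sets of times $S_v$ such
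that, for each node $v$:
\begin{description}
\item{{\rm (a)}} $S_v\subseteq S_{\parent(v)}$ if $v\ne q$;
\item{{\rm (b)}} the window of each request in $\calT_v$ contains a point of $S_v$;
\item{{\rm (c)}} $|S_v|\le 2N_v$, and the interior of each period of $v$ contains at most two points of $S_v$.
\end{description}
\end{lemma}

\begin{proof}
The requests that define the checkpoints of $v$ have disjoint windows, so each
feasible schedule serves $v$ at least $N_v$ times. Also, each window $[a,d]$ of
a request in $\calT_v$ contains a checkpoint of $v$: if $i$ is the largest
index with $\tau_i<a$, then $\tau_{i+1}$ exists and $a\le\tau_{i+1}\le d$.

Let $S_q$ be the set of checkpoints of $q$. For a node $v$ with parent $p$, and
for each checkpoint $\tau$ of $v$, put in $S_v$ the last point of $S_p$ that is
at most $\tau$ and the first one that is at least $\tau$, whenever they exist.
Then (a) holds and $|S_v|\le 2N_v$. The window of a request in $\calT_v$
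contains a checkpoint $\tau$ of $v$ and, by induction, a point of $S_p$. So it
contains one of the two points chosen for $\tau$, which gives~(b). Finally, a
point of $S_v$ in the interior of a period must be the first or the last point
of $S_p$ in this interior.
\end{proof}

By (a) and (b), serving each node $v$ at the times in $S_v$ is a feasible
schedule. We call it the \emph{reference schedule}. It is used only in the
analysis.

\section{Reduction to Deadlines}
\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
If $\calA$ is an $R$-competitive algorithm for {\MLAPD} on a tree $\calT$, then
there is a $(12R+2)$-competitive algorithm $\calB$ for {\MLAP} on $\calT$. If
$\calA$ is deterministic, so is $\calB$.
\end{theorem}

Algorithm~$\calB$ keeps a tentative deadline $\delta_\rho$ for each request
that has arrived, whether it has been served or not. This deadline starts at
$\infty$ and can only decrease. For a set $Z$ of nodes and an interval
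$I=(b,c]$, define the \emph{mass}
\[
m(Z,I)=\sum_{\rho:\,\sigma_\rho\in Z}
\big[\,\omega_\rho(\min\{c,\delta_\rho\})-\omega_\rho(\min\{b,\delta_\rho\})\,\big],
\]
where the sum is over the requests that have arrived and $\omega_\rho(\pm\infty)$
are understood as limits. The mass is additive in $Z$ and in $I$.

\paragraph{Algorithm~$\calB$.}
At each time $t$ when new requests arrive, perform the following \emph{sweep}.
Increase a parameter $s$ from $t$ to $\infty$. Whenever a service tree $X$
first satisfies $m(X,(t,s])=\ell(X)$, \emph{freeze} $X$, that is, set
$\delta_\rho\gets\min\{\delta_\rho,s\}$ for all requests $\rho$ in $X$. For
each $\rho$ whose deadline decreased in this sweep, give $\calA$ a new request
at $\sigma_\rho$ with window $[t,\delta_\rho]$. Copy the services of $\calA$
until time $H$, and at time $H$ buy the smallest service tree containing all
pending requests.

\smallskip

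Freezing $X$ does not change any mass in $(t,s]$, and it stops the mass of $X$
from growing. By continuity, throughout the sweep we have
\begin{equation}\label{eq:feasible}
m(X,(t,s])\le\ell(X)\qquad\text{for all service trees $X$},
\end{equation}
and at its end the same holds for $s=\infty$. Let $\calJ$ be the given
instance, and let $\calJ'$ be the instance given to $\calA$. Note that $\calJ'$
does not depend on the decisions of $\calA$. Let $\delta^\ast_\rho$ be the
final value of $\delta_\rho$, and let $M=\sum_\rho\omega_\rho(\delta^\ast_\rho)$
be the final total mass.

\begin{lemma}\label{lem:dual}
$M\le\opt(\calJ)$.
\end{lemma}

\begin{proof}
Let $(X,s)$ be a service of an optimal schedule that serves at least one
request, and let $t\le s$ be the last arrival time up to $s$. For each request
$\rho$ that it serves, $\omega_\rho(\delta^\ast_\rho)-\omega_\rho(s)$ is at most
the contribution of $\rho$ to $m(X,(t,\infty])$ at the end of the sweep at time
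$t$. By~\eqref{eq:feasible}, the values $\omega_\rho(\delta^\ast_\rho)$ of
these requests add up to at most their waiting costs plus $\ell(X)$. Now sum
over all services.
\end{proof}

Call a service tree $X$ \emph{covered} on $I$ if $m(X_v,I)\ge\ell(X_v)$ for all
$v\in X$. A tree $X$ that is frozen at position $s$ of the sweep at time $t$ is
covered on $(t,s]$. Indeed, its mass equals its weight, and for $v\neq q$ we
can subtract inequality~\eqref{eq:feasible} for the service tree $X-X_v$.

\begin{lemma}\label{lem:covered}
Suppose that $\calJ'$ has a request at $x$ with window $[t,s]$. Then, with
respect to the final masses, some service tree containing $x$ is covered on
$(t,s]$.
\end{lemma}

\begin{proof}
Such a tree $X$ exists when the deadline $s$ is set, and we show that one
exists from then on. New arrivals only add mass. Suppose that a tree $Y$ is
frozen later, at position $s'$ of the sweep at time $t'\ge t$. If $s'\ge s$, no
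mass in $(t,s]$ changes. Otherwise $Y$ is covered on $(t',s']\subseteq(t,s]$,
and no mass outside $Y$ changes. We claim that $X\cup Y$ is now covered on
$(t,s]$. For $v\in X-Y$, the set $(X\cup Y)_v=X_v$ is disjoint from $Y$. For
$v\in Y$, the set $(X\cup Y)_v$ is a disjoint union of $Y_v$ and of subtrees
$X_u$ with $u\in X-Y$. Each of these sets has mass at least its weight.
\end{proof}

\begin{lemma}\label{lem:gaps}
$\opt(\calJ')\le 12M$.
\end{lemma}

\begin{proof}
We use the final masses, and the numbers $N_v$ and sets $S_v$ of $\calJ'$. The
points of $S_v$ split the time axis into intervals of the form $(b,c]$, which
we call the \emph{gaps} of $v$. For an interval $I$, let $\Delta_v(I)$ be the
maximum of $3m(Z,I)-\ell(Z)$ over all subtrees $Z$ rooted at $v$. Writing
$\Delta^+=\max\{\Delta,0\}$, we have
\begin{equation}\label{eq:surplus}
\Delta_v(I)+\ell_v=3m(\{v\},I)+\sum_{u\text{ child of }v}\Delta^+_u(I).
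\end{equation}
If $I$ is split into two intervals $I_1$ and $I_2$, then
$\Delta^+_v(I)\ge\Delta^+_v(I_1)+\Delta^+_v(I_2)$, as one sees by taking the
union of the maximizing subtrees.

Let $\gamma_v$ be the number of gaps $G$ of $v$ with $\Delta_v(G)\ge0$. We
first show that $\gamma_v\ge N_v/2$. Let $[t_i,\tau_i]$, for $i=1,\dots,N_v$,
be the disjoint windows that define the checkpoints of $v$. By
Lemma~\ref{lem:covered}, some subtree $Z$ rooted at $v$ has
$m(Z,(t_i,\tau_i])\ge\ell(Z)$. By Lemma~\ref{lem:reference}(c), the interval
$(t_i,\tau_i]$ meets at most three gaps of $v$, so one of them has
$\Delta_v(G)\ge0$. No gap meets three of the windows, because the middle one
would then contain no point of $S_v$. Thus $\gamma_v\ge N_v/2$.

Next, let $U_v$ be the sum of $\Delta^+_v(G)$ over the gaps $G$ of $v$. The
right-hand side of~\eqref{eq:surplus} is non-negative, and the gaps of $v$
refine the gaps of each child of $v$. Summing~\eqref{eq:surplus} over the gaps
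with $\Delta_v(G)\ge0$ therefore gives
\[
U_v+\gamma_v\ell_v\le 3m(\{v\},(-\infty,\infty])+\sum_{u\text{ child of }v}U_u .
\]
Adding these inequalities over all $v$, we get $\sum_v\gamma_v\ell_v\le3M$. So
the reference schedule costs at most
$2\sum_v\ell_vN_v\le4\sum_v\gamma_v\ell_v\le12M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Algorithm~$\calB$ serves each request $\rho$ by time
$\min\{\delta^\ast_\rho,H\}$, so its waiting cost is at most $M$. The services
copied from $\calA$ have expected cost at most $R\cdot\opt(\calJ')\le12RM$. The
last service costs at most $\opt(\calJ)$, since every feasible schedule buys
each of its nodes. Lemma~\ref{lem:dual} completes the proof.
\end{proof}

\section{A Competitive Algorithm for {\MLAPD}}
\label{sec:deadlines}

\subsection{Intuitions}

If every node of a service spends its own weight on its descendants, then every
level can cost as much as the root, and we lose a factor $D$. In our algorithm
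a node $v$ receives a budget only when it begins a \emph{round}. It then serves
all requests in $\calT_v$ with deadlines before some target time, and it sets
a timer to this time. If $v$ is served again while its timer is running, it is
paid for from the budget of an ancestor. So the cost is determined by the
rounds and their budgets.

Ideally the target of $v$ reaches $\kappa$, the next reference service of $v$,
which can then pay for the round. To reach $\kappa$, node $v$ must pay for
descendants of some total weight $w$, and $w$ is not known online. But if $v$
does reach $\kappa$, it moves these descendants past a time when \emph{all}
ancestors of $v$ have a reference service. None of these ancestors will have to
pay for them again in order to reach its own next reference service. Hence we
can charge the round of $v$ to the rounds of these descendants, with no double
counting.

If the budget is at least $w$ with probability $s/w$, the expected charge is
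$s$, whatever $w$ is. The mean of such a budget is $s$ times the logarithm of
the range of $w$. We can cut this range at $2Ds$, because beyond that point we
can afford to let every ancestor charge the same descendants. Doubling $s$ from
round to round ensures that each ancestor needs to do so only twice.

\subsection{Notations}

Let $d_v$ denote the earliest deadline of a request currently pending in
$\calT_v$, with $d_v=\infty$ if there is none.

For each node $x$ and each ancestor $u$ of $x$, the algorithm keeps a
\emph{mark} $h_x(u)$, initially $-\infty$. The mark $h_x(x)$ is the
\emph{timer} of $x$, and $x$ is \emph{active} at time $t$ if $h_x(x)>t$. The
\emph{key} of $x$ is $\key(x)=\max_uh_x(u)$, and the \emph{guardian} of $x$ is
the highest ancestor that attains this maximum. Informally, $x$ cannot be
served unless its guardian is, and the guardian has nothing due before time
$\key(x)$.

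\subsection{Algorithm~{\RandTree}}

When a request $\rho$ arrives, set $h_x(u)\gets\min\{h_x(u),d_\rho\}$ for all
ancestors $u$ of $\sigma_\rho$ and all $x\in\calT_u$.

At each time $t$ with $t=d_q$, start with $X=\{q\}$ and process the nodes of
the growing set $X$ in order of depth. Nothing is done for an active node. An
inactive node $v$ \emph{begins a round}, as follows.

\begin{enumerate}
\item The \emph{scale} of the round is $s=64\cdot2^j\ell_v$, where $j$ is the
number of earlier rounds of $v$ that began in the current period of $v$. Draw
$\xi$ uniformly from $(0,1]$, independently of all other choices. The
\emph{budget} is $\beta=s\cdot\min\{1/\xi,\,2D\}$.

\item Let $A$ be the set of active nodes whose guardian is a proper descendant
of $v$, and let $W(z)=\ell(\{x\in A:\key(x)<z\})$. The \emph{target} $y$ is the
largest $z\in(t,\infty]$ with $W(z)\le\beta$.

\item For each $x\in A$ with $\key(x)<y$, set $h_x(v)\gets y$. We say that $v$
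\emph{buys} $x$.

\item Set $h_v(v)\gets y$, and $h_v(u)\gets-\infty$ for all proper ancestors
$u$ of $v$.

\item Add to $X$ the paths from $v$ to all pending requests in $\calT_v$ with
deadline smaller than $y$.
\end{enumerate}
When all nodes of $X$ have been processed, issue the service $(X,t)$.

\smallskip

The target exists because the keys of active nodes exceed $t$ and $W$ is
left-continuous. A mark is raised only when it is set to the target $y$ of some
node $v$, as $h_x(v)\gets y$, and after the service we have $d_v\ge y$. Together
with the rule for arrivals, this shows that between services
\begin{equation}\label{eq:marks}
h_x(u)\le d_u\qquad\text{for all $x$ and all ancestors $u$ of $x$}.
\end{equation}
In particular, $q$ is inactive at time $t=d_q$. So it begins a round, with a
target $y>t$, and every request is served by its deadline.

A round of $x$ lasts until the next round of $x$ begins. Every active node is
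in some round, and its timer does not increase during that round.

\subsection{Analysis}

Fix an instance $\calJ$. Let $\Lambda$ be the sum of $\ell_v$ over all rounds,
where $v$ is the node of the round, and let $\Sigma$ be the sum of the scales of
all rounds. For a fixed instance, both random variables are bounded, and
$\Lambda\le\Sigma/64$.

\begin{lemma}\label{lem:cost}
The expected cost of Algorithm~{\RandTree} is at most
$(\ln D+2)\cdot\Exp[\Sigma]$.
\end{lemma}

\begin{proof}
We claim that each node $x$ of a service $(X,t)$ either begins a round or is
bought during this service. Suppose that $x$ is active when the service starts,
and let $g$ be its guardian at that moment. By~\eqref{eq:marks} we have
$d_g\ge\key(x)>t$, so $g\ne q$. As $g\in X$, it was added in Step~5 by a proper
ancestor $v$, whose target satisfies $y>d_g\ge\key(x)$. If $x$ has not been
bought earlier in this service, its marks are unchanged when $v$ is processed,
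and so $v$ buys it. This proves the claim.

The nodes bought in a round have total weight $W(y)\le\beta$. So the cost is at
most $\Lambda$ plus the sum of all budgets. Given the past, a budget has
expectation $s(1+\ln 2D)$, and $1/64+1+\ln 2D\le\ln D+2$.
\end{proof}

It remains to bound $\Exp[\Sigma]$. Let $\kappa_v(t)$ be the first point of
$S_v$ strictly after $t$, or $\infty$ if there is none. It depends only on the
instance. Lemma~\ref{lem:reference} gives the following two properties.
\begin{description}
\item{(P1)} If $u$ is an ancestor of $v$, then $\kappa_u(t)\le\kappa_v(t)$.
\item{(P2)} Each request that arrives in $\calT_v$ after time $t$ has deadline
at least $\kappa_v(t)$.
\end{description}

Consider a round of $v$ that begins at time $t$, and let $\kappa=\kappa_v(t)$.
Its \emph{obstacle} is the set $\{x\in A:\key(x)<\kappa\}$ in Step~2, and we
denote the weight of this set by $w=W(\kappa)$. The round \emph{hits} if
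$y\ge\kappa$, or equivalently if $\beta\ge w$. In this case $v$ buys the whole
obstacle, and we say that it \emph{clears} the current rounds of the nodes in
the obstacle.

\begin{lemma}\label{lem:hits}
Among the rounds of $v$ that begin in one period of $v$, at most three hit.
\end{lemma}

\begin{proof}
After a hit at time $t$, the timer of $v$ is at least $\kappa_v(t)$, and by
(P2) no arrival can bring it below this value. So the next round of $v$, if
any, begins at a time $t'\ge\kappa_v(t)$, and $\kappa_v(t')>\kappa_v(t)$. By
Lemma~\ref{lem:reference}(c), the function $\kappa_v$ takes at most three
values in a period.
\end{proof}

The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:once}
Each round is cleared at most once.
\end{lemma}

\begin{proof}
Suppose that $v$ clears a round of $x$ at time $t$, and let
$\kappa=\kappa_v(t)$. Right after the purchase, the following holds:
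\begin{quote}
$(\ast)$\quad $h_x(v)\ge\kappa$, and $h_x(u)<\kappa$ for each ancestor $u$ of
$x$ that is a proper descendant of $v$.
\end{quote}
We show that $(\ast)$ holds for the rest of this round of $x$. Arrivals only
lower marks, and by (P2) they keep $h_x(v)\ge\kappa$. While $(\ast)$ holds, the
guardian of $x$ is an ancestor of $v$. So $x$ can belong to the set $A$ only in
rounds of proper ancestors of $v$, and purchases by these nodes do not change
the marks in $(\ast)$.

Now suppose that, later in the same round of $x$, we have $x\in A$ in a round of
a node $u$ that begins at time $t'$. As just shown, $u$ is a proper ancestor of
$v$. Since $x$ is active, $t\le t'<h_x(x)<\kappa$, and so
$\kappa_v(t')=\kappa$. By (P1) and $(\ast)$,
\[
\kappa_u(t')\le\kappa_v(t')=\kappa\le h_x(v)\le\key(x).
\]
Thus $x$ is not in the obstacle of this round of $u$.
\end{proof}

Call a round \emph{short} if $w\le s$, \emph{medium} if $s<w\le2Ds$, and
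\emph{long} if $w>2Ds$. A short round always hits. A long round is \emph{final}
if it is the last long round of its node that begins in its period. Let
$\Sigma_{\rm med}$ and $\Sigma_{\rm fin}$ be the sums of the scales of the
medium rounds and of the final long rounds, respectively.

\begin{lemma}\label{lem:medium}
$\Exp[\Sigma_{\rm med}]\le\Exp[\Lambda]$.
\end{lemma}

\begin{proof}
Condition on all random choices made before the budget of a round is drawn.
This determines $s$ and the obstacle. If the round is medium, it hits with
probability $s/w$, and it then clears rounds of nodes with total weight $w$. So
the expected weight that it clears is $s$. By Lemma~\ref{lem:once}, the total
weight cleared in any execution is at most $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:long}
$\Sigma_{\rm fin}\le\Lambda$.
\end{lemma}

\begin{proof}
Fix a round of a node $x$ and a proper ancestor $v$ of $x$. Let $t$ be the
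first time in this round when $x$ is in an obstacle of $v$, if this ever
happens. At that time $h_x(x)\le\key(x)<\kappa_v(t)$. So any later time $t'$ at
which $x$ is active in this round satisfies $t'<\kappa_v(t)$, that is, $(t,t']$
contains no point of $S_v$. If $(t,t']$ contained two checkpoints of $v$, it
would contain the window that defines the second one, contradicting
Lemma~\ref{lem:reference}(b). Hence $t'$ lies in the same period of $v$ as $t$,
or in the next one.

It follows that, during one round, $x$ is in the obstacles of at most two final
rounds of each proper ancestor. So the obstacles of all final rounds have total
weight at most $2D\Lambda$. Each of them has weight greater than $2D$ times the
scale of its round.
\end{proof}

\begin{theorem}\label{thm:deadlines}
Algorithm~{\RandTree} is $1792\,(\ln D+2)$-competitive for {\MLAPD}.
\end{theorem}

\begin{proof}
Consider the rounds of a node $v$ that begin in one period. Their scales are
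$64\ell_v,128\ell_v$, and so on. By Lemma~\ref{lem:hits}, at most three of them
are short. If all are short, their scales add up to at most $448\ell_v$.
Otherwise, let $s$ be the scale of the last round that is not short. This round
is medium or final, and at most three rounds follow it, so the scales add up to
less than $16s$.

A node with $N_v=0$ is never served. Any other node has $N_v+1\le2N_v$ periods.
Therefore
\[
\Sigma\le896\sum_v\ell_vN_v+16\,(\Sigma_{\rm med}+\Sigma_{\rm fin}).
\]
Taking expectations and applying Lemmata~\ref{lem:reference},
\ref{lem:medium} and~\ref{lem:long}, we get
\[
\Exp[\Sigma]\le896\cdot\opt(\calJ)+32\cdot\Exp[\Lambda]
\le896\cdot\opt(\calJ)+\tfrac12\Exp[\Sigma].
\]
Thus $\Exp[\Sigma]\le1792\cdot\opt(\calJ)$, and the theorem follows from
Lemma~\ref{lem:cost}.
\end{proof}

We have not tried to optimize the constant. The assumption that the adversary
is oblivious is used in Lemma~\ref{lem:medium}, where $\kappa_v(t)$ must not
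depend on the budget.

\section{A Competitive Algorithm for {\MLAP}}
\label{sec:general}

Theorems~\ref{thm:reduction} and~\ref{thm:deadlines} together give our main
result.

\begin{theorem}\label{thm:main}
There is a randomized $O(\log D)$-competitive online algorithm for {\MLAP} on
trees of depth $D\ge2$.
\end{theorem}

For deep trees this can be strengthened. The \emph{caterpillar dimension} $C$
of $\calT$ is the least number for which the nodes can be partitioned into
downward paths so that each root-to-leaf path meets at most $C$ of them.
Clearly $C\le D$, and the heavy path decomposition~\cite{sleator} shows that
$C\le1+\log_2n$. Turoczy and Lin~\cite{turoczy} introduced this parameter in
the study of {\MLAPD}. We reduce the depth to $C$ by applying the usual
doubling technique for paths (see~\cite[Section~7]{mlap}) to each path of the
partition.

\begin{theorem}\label{thm:caterpillar}
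There are randomized $O(\log(C+1))$-competitive online algorithms for {\MLAP}
and {\MLAPD} on trees of caterpillar dimension $C$. In particular, the ratio is
$O(\log\log n)$ on trees with $n\ge4$ nodes.
\end{theorem}

\begin{proof}
Fix a partition that attains $C$. For a node $v$ on a path $P$ of the
partition, let $z_v$ be the weight of the part of $P$ from its top node down to
$v$, inclusive, and let $\phi(v)=(P,\lceil\log_2z_v\rceil)$. Define a forest
$\calT'$ whose nodes are the pairs $\phi(v)$. The node $(P,j)$ has weight $2^j$.
It is a root if $q\in P$, and otherwise its parent is $\phi(p)$, where $p$ is
the parent of the top node of $P$. This forest has depth at most $C$. Move each
request from $v$ to $\phi(v)$.

If $X$ is a service tree of $\calT$, then $\phi(X)$ is closed under taking
parents. If $X\cap P$ has weight $z>0$, then $\phi(X\cap P)$ has weight at most
$\sum_{j\le\lceil\log_2z\rceil}2^j<4z$. So the optimum cost in $\calT'$ is at
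most four times that in $\calT$.

Conversely, given a service $Y$ in $\calT'$, take the union of the sets
$\{v\in P:z_v\le2^j\}$ over all $(P,j)\in Y$. This union contains each $v$ with
$\phi(v)\in Y$, it is a service tree of $\calT$, and its weight is at most that
of $Y$. We can thus run the algorithm of Theorem~\ref{thm:deadlines} or
Theorem~\ref{thm:main} on each tree of $\calT'$ and translate its services to
$\calT$. This does not increase the service cost or delay any request.
\end{proof}

\end{document}
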